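\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\id}{\operatorname{id}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\title{Fatou--Bieberbach domains in rationally connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a smooth rational curve with ample normal bundle in a complex
manifold of dimension $n\ge2$. We prove that every neighborhood of $C$ contains
an open set biholomorphic to $\C^n$. Hence every rationally connected projective
manifold, and in particular every Fano manifold, is covered by finitely many
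open copies of $\C^n$, whether or not it is rational. No automorphisms of the
manifold are used. Instead, we show that a fixed Fatou--Bieberbach model
survives any small regluing of the conical region containing it. Applications
include the determination of the smooth projective hypersurfaces that contain
an open copy of $\C^n$, a characterization of rational connectedness by entire
embeddings of small order, and Fatou--Bieberbach domains in twistor spaces and
in complements of hypersurfaces of low degree.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Which complex manifolds of dimension $n$ contain $\C^n$ as an open subset? We
call such a subset a \emph{Fatou--Bieberbach domain}. Kodaira~\cite{K71} proved
that a compact manifold containing one has no nonzero pluricanonical forms.
Among projective manifolds, the natural candidates for a converse are the
rationally connected ones, in which any two points lie on a rational curve.
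They include all Fano manifolds~\cite{Ca,KMM}. The algebraic converse is false:
smooth cubic and quartic threefolds are irrational~\cite{CG,IM}, so they have
no Zariski open subset isomorphic to $\C^3$. Theorem~\ref{thm:rc} below shows
that the holomorphic converse holds for every rationally connected manifold.

The question is the injective form of a basic problem of Oka theory, for which
see~\cite{F17}. A manifold is strongly dominable if each of its points is the
image of $0$ under an entire map whose differential at $0$ is invertible. An,
Du, Guo, Wang and Xie~\cite{ADGWX1,ADGWX2} proved that this condition implies
the Oka property, and they obtained many new Oka manifolds. Injectivity is a
much stronger requirement. For instance, a compact complex torus is Oka, but
by Kodaira's theorem it contains no Fatou--Bieberbach domain. The new
conclusion in the theorems below is injectivity; no priority is claimed for
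the dominability and Oka statements that they imply.

The closest antecedents construct entire embeddings from automorphisms.
Attracting basins in $\C^n$ were treated by Rosay and Rudin~\cite{RR}, and
Varolin~\cite{Va} obtained Fatou--Bieberbach domains in all Stein manifolds
with the density property; see~\cite{FK} for examples. Forstneri\v c and
Wold~\cite{FW} produced families of such domains avoiding compact obstacles.
Du, Guo, Wang and Xie~\cite[Theorem~1.1(ii)]{DGWX}, whose paper is the
starting point of this one, handled unbounded logarithmic obstacles by moving
one fixed model with complete flows. A quartic threefold has only finitely
many automorphisms and no nonzero holomorphic vector fields. We retain the
idea of a fixed model, but we replace the flows by a nonlinear Cousin problem
along a rational curve.

Recall that a vector bundle $\bigoplus_j\OO(a_j)$ on $\PP^1$ is ample if every
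$a_j\ge1$. For a normal crossing divisor $D\subset X$, let $T_X(-\log D)$
denote the bundle of vector fields tangent to $D$. All the existence results
come from the following local statement, in which $X$ need not be compact,
K\"ahler, or algebraic.

\begin{theorem}\label{thm:general}
Let $X$ be a complex manifold of dimension $n\ge2$, and let $C\subset X$ be a
smooth rational curve with ample normal bundle. Fix a point $q\in C$, a compact
set $K\subset C\setminus\{q\}$, and a neighborhood $W$ of $C$.
\begin{enumerate}
\item[(i)] There is an open set $U$ biholomorphic to $\C^n$ with
$K\subset U\subset W$.
\item[(ii)] If $D\subset W$ is a smooth closed hypersurface with
$C\cap D=\{q\}$ and $T_X(-\log D)|_C\otimes\OO(-1)$ is ample, then $U$ can be
chosen disjoint from $D$.
\end{enumerate}
\end{theorem}

Ampleness cannot be weakened to $a_j\ge0$, as the product of $\PP^1$ with a
ball shows. The difficulty is that a neighborhood of $C$ is in general not
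biholomorphic to a neighborhood of the zero section of its normal bundle. It
is only a small deformation of one, and the required map is defined on all of
$\C^n$.

There are three parts to the argument. Near $C$ we first find a polydisc and a
cone, glued along an annular collar by a map close to the identity. Next we
split that map by its Laurent expansion, move the gluing far out along the
cone, and pull it back by a fixed quadratic automorphism of $\C^n$. This
produces a new polydisc and a new cone, embedded in the union of the old ones
and glued with a smaller error. Finally, the automorphism is repelling at the
origin, so iteration gives an increasing sequence of embedded balls whose
union is biholomorphic to $\C^n$.

The principal application is the following.

\begin{theorem}\label{thm:rc}
Let $X$ be a rationally connected projective manifold of dimension $n$. Every
point of $X$ has an open neighborhood biholomorphic to $\C^n$, so finitely many
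such sets cover $X$. If $n\ge3$, every finite subset of $X$ has such a
neighborhood.
\end{theorem}

Conversely, a projective manifold containing a Fatou--Bieberbach domain is
uniruled (Lemma~\ref{lem:uniruled}). This settles the opening question for two
standard classes.

\begin{corollary}\label{cor:hypersurfaces}
A projective manifold of Picard number one contains a Fatou--Bieberbach domain
if and only if it is Fano. A smooth hypersurface of degree $d$ in $\PP^{n+1}$
contains one if and only if $d\le n+1$.
\end{corollary}

A growth condition gives an equivalence in general. For a holomorphic map $F$
from $\C^n$ to a compact K\"ahler manifold, put
\[
 n_F(t)=t^{2-2n}\int_{\|\xi\|<t}|DF|^2\,dV,\qquad
 T_F(t)=\int_1^t n_F(s)\,\frac{ds}{s}.
\]
The \emph{order} of $F$ is $\limsup_{t\to\infty}\log T_F(t)/\log t$. It does not
depend on the K\"ahler metric or on the Hermitian norm on $\C^n$.

\begin{theorem}\label{thm:order}
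For a connected compact K\"ahler manifold $X$ of dimension $n$, the following
are equivalent.
\begin{enumerate}
\item[(a)] $X$ is projective and rationally connected.
\item[(b)] For every $\rho>0$ there is an injective holomorphic map
$\C^n\to X$ of order less than $\rho$.
\item[(c)] There is an injective holomorphic map $\C^n\to X$ of order less
than $2$.
\end{enumerate}
\end{theorem}

The implication (c)$\Rightarrow$(a) is due to Campana and
Winkelmann~\cite{CW}, who proved it for all nondegenerate meromorphic maps.

Part~(ii) of Theorem~\ref{thm:general} is designed for open varieties. Let $D$
be a simple normal crossing divisor in a projective manifold $X$. A
\emph{very free $\mathbb A^1$-curve} on $(X,D)$ is a morphism
$\gamma:\PP^1\to X$ such that $\gamma^{-1}(D)\subset\{\infty\}$ and
$\gamma^*T_X(-\log D)$ is ample.

\begin{theorem}\label{thm:log}
If $\dim X\ge3$ and $(X,D)$ has a very free $\mathbb A^1$-curve, then
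$X\setminus D$ contains a Fatou--Bieberbach domain. In particular, for $n\ge3$
this holds for the complement of a general hypersurface of degree at most $n$
in $\PP^n$.
\end{theorem}

The local theorem also applies far from algebraic geometry.

\begin{corollary}\label{cor:twistor}
The twistor space of an anti-self-dual four-manifold is covered by open sets
biholomorphic to $\C^3$. Every finitely presented group is the fundamental
group of a compact complex threefold covered by finitely many such sets.
\end{corollary}

We do not decide whether the domains in Theorem~\ref{thm:rc} can be made
dense, or which of the remaining uniruled manifolds contain
Fatou--Bieberbach domains.

Section~\ref{sec:splitting} proves the splitting lemma and
Section~\ref{sec:transport} gives the inductive step.
Theorem~\ref{thm:general} is proved in Section~\ref{sec:embeddings} and applied
in Sections~\ref{sec:compact} and~\ref{sec:log}. Appendix~\ref{app:basin}
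contains the standard criterion used to recognize $\C^n$.

\section{Gluing data and Laurent splitting}\label{sec:splitting}

In this section we define the objects on which the induction runs, and we show
that each of them contains an embedded infinite tube. Write
$x=(x_1,\ldots,x_n)=(z,w)$, where $z=x_1$ and $w=(x_2,\ldots,x_n)$. For
coordinate vectors, $|\cdot|$ is the maximum norm. We use the following
polydisc, cone, collar, and tube:
\[
 \begin{aligned}
 P&=\{|z|<13,\ |w|<3\},&\qquad \Gamma&=\{|z|>2,\ |w|<|z|\},\\
 A&=\{4<|z|<13,\ |w|<3\},& T&=\{|w|<1\}.
 \end{aligned}
\]
Every point within distance $1/2$ of a point of $A$ belongs to $\Gamma$.

Let $X$ be a complex manifold of dimension $n$ and let $0<\eta\le1/2$. A
\emph{gluing in $X$ with error at most $\eta$} is a triple $(f,\Theta,g)$,
where $f:P\to X$ and $\Theta:\Gamma\to X$ are injective holomorphic maps and
$g:A\to\Gamma$ is holomorphic, such that
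\begin{gather}
 f=\Theta\circ g\ \text{ on }A,\qquad \sup_A|g-\id|\le\eta,
 \label{eq:glue}\\
 f(P\cap\{|z|\le7\})\cap\Theta(\Gamma\cap\{|z|\ge10\})=\varnothing.
 \label{eq:separate}
\end{gather}
Its \emph{image} is $f(P)\cup\Theta(\Gamma)$.

The first lemma is an elementary relative of Forstneri\v c's compositional
splitting theorem~\cite[Theorem~4.1]{F03}. The feature needed here is the decay
of the outer factor.

\begin{lemma}\label{lem:splitting}
There is a constant $c\ge1$ with the following property. If
$g:A\to\C^n$ is holomorphic and $\sup_A|g-\id|\le\eta\le\eta_0:=1/(2c)$, then
there are injective holomorphic maps
\[
 \alpha:T\cap\{|z|<11\}\to P,\qquad \beta:T\cap\{|z|>6\}\to\Gamma
\]
such that $g\circ\alpha=\beta$ on $T\cap\{6<|z|<11\}$ and
\begin{equation}\label{eq:decay}
 |\alpha(x)-x|\le c\eta,\qquad |\beta(x)-x|\le\frac{c\eta}{|z|}.
\end{equation}
\end{lemma}
\begin{proof}
Set
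\[
 V_+=\{|z|<12,\ |w|<2\},\qquad V_-=\{|z|>5,\ |w|<2\},\qquad V=V_+\cap V_-.
\]
The Laurent expansion in $z$ writes each bounded holomorphic map $v:V\to\C^n$
as $\Pi_+v+\Pi_-v$. Here $\Pi_\pm v$ is holomorphic on $V_\pm$, and $\Pi_-v$
contains exactly the negative powers. Cauchy's formula bounds $\Pi_+v$ for
$|z|\le9$ and $\Pi_-v$ for $|z|\ge8$, and the identity $v=\Pi_+v+\Pi_-v$ bounds
each on the rest of its domain. Thus
$\sup_{V_\pm}|\Pi_\pm v|\le c_0\sup_V|v|$ for an absolute constant $c_0\ge1$.
Take $c=5c_0$, so that $c_0\eta\le1/10$.

Put $h=g-\id$. The polydisc of radius $1$ about any $x\in V$ lies in $A$. By
Cauchy's estimates, $h$ is $2\eta$-Lipschitz on the closed polydisc of radius
$1/2$ about $x$. Therefore
\[
 v\longmapsto\Pi_+\bigl(h\circ(\id-v)|_V\bigr)
\]
is a contraction of the closed ball of radius $1/2$ in the Banach space of
bounded holomorphic maps $V_+\to\C^n$. Let $h_+$ be its fixed point, and define
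\[
 \alpha=\id-h_+,\qquad h_-=\Pi_-(h\circ\alpha|_V),\qquad \beta=\id+h_-.
\]
On $V$ we have $g\circ\alpha=\id-h_++h\circ\alpha=\beta$. Also
$|h_\pm|\le c_0\eta$, and the Schwarz lemma at $z=\infty$ gives
$|h_-|\le5c_0\eta/|z|$. This proves \eqref{eq:decay}. In particular, the
restrictions of $\alpha$ and $\beta$ to the domains in the statement take
values in $P$ and $\Gamma$.

Suppose that $\alpha(x)=\alpha(x')$ for two points of $T\cap\{|z|<11\}$. Then
$|x-x'|\le2c_0\eta<1/2$. The polydisc of radius $1$ about $x$ lies in $V_+$, so
\[
 |x-x'|=|h_+(x)-h_+(x')|\le2c_0\eta\,|x-x'|,
\]
and $x=x'$. The same argument on $V_-$ shows that $\beta$ is injective.
\end{proof}

\begin{lemma}\label{lem:tube}
Let $(f,\Theta,g)$ be a gluing with error at most $\eta_0$, and let
$\alpha,\beta$ be given by Lemma~\ref{lem:splitting}. Then
\begin{equation}\label{eq:tube}
 \Phi=\begin{cases}
 f\circ\alpha&\text{on }T\cap\{|z|<11\},\\
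 \Theta\circ\beta&\text{on }T\cap\{|z|>6\}
 \end{cases}
\end{equation}
is an injective holomorphic map from $T$ into the image of the gluing.
\end{lemma}
\begin{proof}
On the overlap, $\alpha$ takes values in $A$ and
$f\circ\alpha=\Theta\circ g\circ\alpha=\Theta\circ\beta$. Each of the two
formulas is injective on its own domain. If neither domain contains both of two
given points, then one of them, $x$, has $|x_1|\le6$, and the other, $x'$, has
$|x'_1|\ge11$. By \eqref{eq:decay}, $|\alpha(x)_1|\le7$ and
$|\beta(x')_1|\ge10$. Hence $\Phi(x)\ne\Phi(x')$ by \eqref{eq:separate}.
\end{proof}

\section{Transport of the gluing}\label{sec:transport}

The tube $\Phi$ is attached to the cone by $\beta$, which tends to the identity
as $z\to\infty$. To exploit this, we send the collar far out along the tube by
an automorphism whose inverse has a controlled Lipschitz constant.

Fix $\delta=1/13$. For $R\ge5$, consider the polynomial automorphism
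\begin{equation}\label{eq:model}
 G(x)=\bigl(R(x_1^2+x_n),\ \delta x_1,\ldots,\delta x_{n-1}\bigr).
\end{equation}
It is a H\'enon map for $n=2$, and for general $n$ it is of the shift-like type
studied by Bedford and Pambuccian~\cite{BP}. Its inverse is
\[
 G^{-1}(y)=\bigl(y_2/\delta,\ldots,y_n/\delta,\ y_1/R-y_2^2/\delta^2\bigr).
\]
On $\{|w|\le2\}$ this inverse is Lipschitz with constant $L=1+4/\delta^2$,
which does not depend on $R$. On $\Gamma$ we have
\begin{equation}\label{eq:quadratic}
 |x_1|<\tfrac12|x_1|^2\le|x_1^2+x_n|\le\tfrac32|x_1|^2.
\end{equation}
This estimate and the choice of $\delta$ give
\begin{equation}\label{eq:inclusions}
 G(P)\subset T,\qquad G(\Gamma)\subset\Gamma\cap\{|z|>2R\}.
\end{equation}

\begin{lemma}\label{lem:transport}
Assume $R\ge Lc$. Let $(f,\Theta,g)$ be a gluing with error at most
$\eta\le\eta_0$, and let $\beta$ and $\Phi$ be as in Lemma~\ref{lem:tube}. Then
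\[
 f'=\Phi\circ G|_P,\qquad \Theta'=\Theta\circ G|_\Gamma,\qquad
 g'=G^{-1}\circ\beta\circ G|_A
\]
form a gluing with error at most $\eta/2$, whose image is contained in that of
$(f,\Theta,g)$.
\end{lemma}
\begin{proof}
By \eqref{eq:inclusions} and Lemma~\ref{lem:tube}, the maps $f'$ and $\Theta'$
are well defined and injective, and they take values in the old image. It
remains to verify \eqref{eq:glue} and \eqref{eq:separate}.

\smallskip\noindent\emph{Step 1: the new error.}
Let $x\in A$. Since $A\subset P\cap\Gamma$, the point $G(x)$ lies in
$T\cap\{|z|>2R\}$, where $\beta$ is defined. Both $G(x)$ and $\beta(G(x))$ lie
in $\{|w|\le2\}$. Hence \eqref{eq:decay} gives
\[
 |g'(x)-x|\le L\,|\beta(G(x))-G(x)|\le\frac{Lc\eta}{2R}\le\frac\eta2.
\]
In particular $g'(A)\subset\Gamma$, and on $A$ we have
$\Theta'\circ g'=\Theta\circ\beta\circ G=\Phi\circ G=f'$.

\smallskip\noindent\emph{Step 2: the new separation.}
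Suppose that $\Phi(G(x))=\Theta(G(y))$, where $x\in P$, $|x_1|\le7$,
$y\in\Gamma$, and $|y_1|\ge10$. Note that
$G(y)\in\Gamma\cap\{|z|\ge10\}$.

If $|G(x)_1|\le6$, then $\Phi(G(x))=f(\alpha(G(x)))$ belongs to
$f(P\cap\{|z|\le7\})$. This contradicts \eqref{eq:separate} for the old gluing.

If $|G(x)_1|>6$, then $\Phi(G(x))=\Theta(\beta(G(x)))$, and the injectivity of
$\Theta$ gives $\beta(G(x))=G(y)$. This is impossible, because
\[
 |\beta(G(x))_1|\le R(49+3)+1<R(100-10)\le|G(y)_1|.\qedhere
\]
\end{proof}

\section{Entire embeddings}\label{sec:embeddings}

We now iterate Lemma~\ref{lem:transport} and then construct an initial gluing
near the curve. The differential $S=DG(0)$ permutes the coordinate axes
cyclically:
\begin{equation}\label{eq:cyclic}
 Se_j=\delta e_{j+1}\quad(j<n),\qquad Se_n=Re_1.
\end{equation}
Thus $S^n=\lambda^nI_n$, where $\lambda=(R\delta^{n-1})^{1/n}$. Averaging the
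Euclidean inner product over the finite group generated by $S/\lambda$ gives a
Hermitian norm with $\|Sv\|=\lambda\|v\|$ for all $v$. Fix any $R\ge Lc$ for
which $\lambda>8$, and put
\[
 a=\frac1{2\lambda},\qquad b=\frac2\lambda,\qquad B=\{\|x\|<r\}.
\]
Then $b^2<a<b<1/4$.

\begin{lemma}\label{lem:stability}
For every sufficiently small $r>0$ there is $\eta\in(0,\eta_0]$ with the
following property. For each gluing $(f,\Theta,g)$ with error at most $\eta$,
in any manifold $X$, there is an open set $U$ biholomorphic to $\C^n$ such that
\[
 f(B)\subset U\subset f(P)\cup\Theta(\Gamma).
\]
\end{lemma}
\begin{proof}
Starting with $(f_0,\Theta_0,g_0)=(f,\Theta,g)$, Lemma~\ref{lem:transport}
produces gluings $(f_k,\Theta_k,g_k)$ with errors at most $\eta$ and with
decreasing images. Denote the associated maps by $\alpha_k,\beta_k,\Phi_k$.

Each $\alpha_k$ is injective on the unit polydisc and is within $c\eta$ of the
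identity. For small $\eta$, its inverse is therefore defined on $\{|x|<1/2\}$
and is within $c\eta$ of the identity there. By Cauchy's estimates, it is
$O(\eta)$-close to the identity in $C^2$ on $\{|x|\le1/4\}$, uniformly in $k$.
Take $r$ so small that $B\subset\{|x|<1/4\}$, and set
\[
 \varphi_k=G^{-1}\circ\alpha_k^{-1}|_B.
\]
The second derivatives of these maps are bounded independently of $k$. Choosing
first $r$ and then $\eta$ small makes $D\varphi_k$ as close to $S^{-1}$ as we
wish, uniformly on $B$ and in $k$. We may thus arrange that
\[
 a\|v\|\le\|D\varphi_k(x)v\|\le b\|v\|\quad(x\in B),\qquad
 \|\varphi_k(0)\|<r/4.
\]
It follows that $\varphi_k(B)\subset\frac12B$. By \eqref{eq:tube},
\[
 f_{k+1}\circ\varphi_k=\Phi_k\circ\alpha_k^{-1}=f_k\quad\text{on }B.
\]
Lemma~\ref{lem:basin} now shows that $U=\bigcup_kf_k(B)$ is biholomorphic to
$\C^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
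Fix $B$ and $\eta$ as in Lemma~\ref{lem:stability}. Choose a coordinate
$z:C\to\PP^1$ with $z(q)=\infty$. After multiplying $z$ by a small constant, we
have $z(K)\times\{0\}\subset B$. Let $N$ be the normal bundle of $C$.

\smallskip\noindent\emph{Step 1: the cone inside the normal bundle.}
Write $N=\bigoplus_{j=2}^n\OO(a_j)$ with $a_j\ge1$, and let $s_j$ be a section
of the $j$th summand with divisor $a_jq$. These sections form a frame over
$C\setminus\{q\}$. For $\varepsilon>0$, define the biholomorphism
\[
 \iota_\varepsilon:\C^n\longrightarrow N|_{C\setminus\{q\}},\qquad
 \iota_\varepsilon(x)=\varepsilon\sum_{j=2}^nx_js_j(z).
\]
Each $zs_j$ is holomorphic on all of $C$, because $a_j\ge1$. On $\Gamma$ we have
\begin{equation}\label{eq:bounded}
 \iota_\varepsilon(x)=\varepsilon\sum_{j=2}^n\frac{x_j}{z}\,(zs_j)(z),\qquad
 \left|\frac{x_j}{z}\right|<1.
\end{equation}
Thus $\iota_\varepsilon(P\cup\Gamma)$ lies within distance $O(\varepsilon)$ of
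the zero section. This is the only use of the ampleness of $N$.

\smallskip\noindent\emph{Step 2: the initial gluing.}
The discs $C_0=\{|z|<14\}$ and $C_\infty=\{1<|z|\le\infty\}$ are Stein
submanifolds of $X$. By the tubular neighborhood theorem of Docquier--Grauert
and Siu~\cite[Theorem~3.3.3]{F17}, for $i\in\{0,\infty\}$ there is a
biholomorphism $\nu_i$ from a neighborhood of the zero section of $N|_{C_i}$
onto a neighborhood of $C_i$ in $X$. We normalize it to induce the identity on
$C_i$ and on $N|_{C_i}$. By Step~1, for small $\varepsilon$ the maps
\[
 f=\nu_0\circ\iota_\varepsilon|_P,\qquad
 \Theta=\nu_\infty\circ\iota_\varepsilon|_\Gamma
\]
are well defined and injective, and their images are relatively compact in $W$.

In the frame $(s_j)$, near the annulus $\{4\le|z|\le13\}$ of the zero section,
\[
 \nu_\infty^{-1}\circ\nu_0(z,w)=\bigl(z+O(|w|),\ w+O(|w|^2)\bigr).
\]
Consequently
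$g=\iota_\varepsilon^{-1}\circ\nu_\infty^{-1}\circ\nu_0\circ\iota_\varepsilon$
satisfies $\sup_A|g-\id|=O(\varepsilon)$, and $f=\Theta\circ g$ on $A$. The two
sets in \eqref{eq:separate} lie within distance $O(\varepsilon)$ of the
disjoint compact subsets $\{|z|\le7\}$ and $\{10\le|z|\le\infty\}$ of $C$. For
small $\varepsilon$, the triple $(f,\Theta,g)$ is therefore a gluing with error
at most $\eta$. Since $K\subset f(B)$, Lemma~\ref{lem:stability} proves (i).

\smallskip\noindent\emph{Step 3: avoiding the hypersurface.}
Let $m\ge1$ be the contact order of $C$ and $D$ at $q$. There are coordinates
$(u,y_2,\ldots,y_n)$ centered at $q$ in which
\[
 C=\{y_2=\cdots=y_n=0\},\qquad D=\{y_2=u^m\}.
\]
To see this, let $h$ be a local equation of $D$. If $m=1$, take defining
functions $y_2,\ldots,y_n$ for $C$ and put $u=h+y_2$. If $m\ge2$, choose $u$
with $h=u^m$ on $C$, put $y_2=u^m-h$, and complete $y_2$ to a system of
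defining functions for $C$.

Scale $z$ down further, so that $\overline{C_\infty}$ lies in this chart. Let
$\nu_\infty$ send the normal vector $\sum y_j\partial_{y_j}$ at $u$ to the point
$(u,y_2,\ldots,y_n)$.

Let $N'\subset N$ be the image sheaf of $T_X(-\log D)|_C\otimes\OO(-q)$. It
equals $N$ away from $q$, and it is an ample vector bundle because it is a
quotient of one. Near $q$ the logarithmic vector fields are generated by
\[
 (y_2-u^m)\partial_{y_2},\qquad \partial_u+mu^{m-1}\partial_{y_2},\qquad
 \partial_{y_3},\ldots,\partial_{y_n}.
\]
Hence the $\partial_{y_2}$-component of every local section of $N'$ is
divisible by $u^m$.

Now repeat Steps~1 and~2, choosing the $s_j$ from a splitting of $N'$. Each
$zs_j$ is then a section of $N'$. By \eqref{eq:bounded}, every point of
$\Theta(\Gamma)$ satisfies $u\ne0$ and $|y_2|\le M\varepsilon|u|^m$, with $M$
independent of $\varepsilon$. Thus $\Theta(\Gamma)$ misses $D$ for small
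$\varepsilon$. So does $f(P)$, which is close to a compact subset of
$C\setminus\{q\}$. Lemma~\ref{lem:stability} gives (ii).
\end{proof}

\section{Rationally connected manifolds and twistor spaces}\label{sec:compact}

The covering statements need only a supply of suitable curves. For
Theorem~\ref{thm:order} we also follow the degrees of the curves created by the
iteration.

\subsection{Coverings by copies of Euclidean space}

\begin{proof}[Proof of Theorem~\ref{thm:rc}]
Suppose $n\ge3$. Every finite subset of $X$ lies on a smooth rational curve $C$
for which $T_X|_C$ is ample~\cite[Theorem~IV.3.9]{Kol}. The normal bundle is a
quotient of $T_X|_C$, so it is ample too. Apply Theorem~\ref{thm:general}(i)
with $K$ equal to the finite set and with $q\in C\setminus K$.

If $n\le2$, then $X$ is $\PP^1$ or is obtained from $\PP^2$ or a Hirzebruch
surface by blowing up points. The standard charts of these spaces and of the
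blow-ups cover $X$ by copies of $\C^n$. In all cases, compactness gives a
finite subcover.
\end{proof}

The necessary condition is a volume argument in the spirit of Kodaira's
theorem.

\begin{lemma}\label{lem:uniruled}
If a projective manifold $X$ contains a Fatou--Bieberbach domain, then $K_X$ is
not pseudoeffective. In particular, $X$ is uniruled.
\end{lemma}
\begin{proof}
A semipositively curved singular metric on $K_X$ defines a measure on $X$ whose
density in every holomorphic chart is $e^\psi$, with
$\psi\not\equiv-\infty$ plurisubharmonic. The measure is finite, because $X$ is
compact and $\psi$ is locally bounded above. In a chart onto $\C^n$, the
function $e^\psi$ would be subharmonic and integrable. The mean value
inequality on large balls would then force it to vanish identically, a
contradiction. The last assertion is the uniruledness criterion
of~\cite{BDPP}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hypersurfaces}]
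For the manifolds in question, either $-K_X$ is ample or $K_X$ is nef. For a
hypersurface, $K_X=\OO_X(d-n-2)$, so the first case occurs exactly when
$d\le n+1$. Fano manifolds are rationally connected~\cite{Ca,KMM}, so
Theorem~\ref{thm:rc} applies in the first case. Lemma~\ref{lem:uniruled}
applies in the second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twistor}]
The twistor space is an $S^2$-bundle over the four-manifold, and its fibers are
rational curves with normal bundle $\OO(1)\oplus\OO(1)$~\cite{AHS}. Apply
Theorem~\ref{thm:general}(i) to each fiber. Every finitely presented group is
the fundamental group of a closed oriented four-manifold. By Taubes~\cite{Ta},
its connected sum with sufficiently many copies of $\overline{\C\PP}{}^2$ has
an anti-self-dual metric. The resulting twistor space is compact and has the
same fundamental group.
\end{proof}

\subsection{Order of growth}

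\begin{proof}[Proof of Theorem~\ref{thm:order}]
Clearly (b) implies (c). Campana and Winkelmann~\cite{CW} proved that a compact
K\"ahler $n$-fold receiving a nondegenerate meromorphic map of order less than
$2$ from $\C^n$ is rationally connected, and hence projective. Thus (c) implies
(a).

Assume (a). For $n=1$, use the inclusion $\C\subset\PP^1$. For $n\ge2$ there is
a smooth rational curve $C$ with ample normal bundle. For $n\ge3$ this was
recalled above. On a rational surface, pull back a general line of $\PP^2$ or a
general section of positive self-intersection of a Hirzebruch surface. Apply
Section~\ref{sec:embeddings} to $C$, and let $F:\C^n\to U$ be the map of
Lemma~\ref{lem:basin}. Let $\kappa$ be a K\"ahler form. The constants $M_i$
below may depend on $R$, but not on $k$.

\smallskip\noindent\emph{Step 1: the degree doubles at each stage.}
Take for $W$ a smooth tubular neighborhood of $C$, so thin that
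$H=\nu_\infty(N_q)\cap W$ is a closed hypersurface in $W$ meeting $C$
transversally at $q$ only. For small $\varepsilon$, the image of the initial
gluing is relatively compact in $W$ and misses $H$.

Fix $w$ with $|w|<1$. For $|z|>6$,
\[
 \Phi_k(z,w)=\Theta_0\bigl(G^k(\beta_k(z,w))\bigr).
\]
This curve stays in a compact part of the chart $\nu_\infty$, so
$\Phi_k(\cdot,w)$ extends to a holomorphic map $\PP^1\to W$. By
\eqref{eq:decay} and \eqref{eq:quadratic}, the first coordinate of
$G^k(\beta_k(z,w))$ has a pole of order $2^k$ at infinity. The extended curve
therefore meets $H$ only at $z=\infty$, with multiplicity $2^k$. Since
$H_2(W,\Z)=\Z[C]$, its area is $2^k\int_C\kappa$.

\smallskip\noindent\emph{Step 2: energy in all directions.}
The map $G$ sends each line parallel to $e_n$ bijectively onto a line parallel
to $e_1$. As $f_k=\Phi_{k-1}\circ G$, Step~1 and Fubini's theorem give
\begin{equation}\label{eq:energy}
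 \int_B|Df_k\,e_n|^2\,dV\le M_12^k\qquad(k\ge1).
\end{equation}
For $0\le j<n$, put
$\varphi_{k,k+j}=\varphi_{k+j-1}\circ\cdots\circ\varphi_k$, with
$\varphi_{k,k}=\id$, and let $v_{k,j}=(D\varphi_{k,k+j})^{-1}e_n$. If $r$ and
$\eta$ were chosen small enough, $v_{k,j}$ is uniformly close to $S^je_n$. By
\eqref{eq:cyclic}, these $n$ vector fields then form a frame on $B$ whose
matrix has a uniformly bounded inverse.

Since $f_k=f_{k+j}\circ\varphi_{k,k+j}$, we have
$Df_k\,v_{k,j}=(Df_{k+j}\,e_n)\circ\varphi_{k,k+j}$. The maps $\varphi_{k,k+j}$
are injective, with Jacobians bounded away from zero uniformly in $k$. A change
of variables in \eqref{eq:energy} yields
\[
 \int_B|Df_k|^2\,dV\le M_22^k\qquad(k\ge1).
\]

\smallskip\noindent\emph{Step 3: comparison with large balls.}
Use the notation of Lemma~\ref{lem:basin}, and put $t_k=sb^{-k}$. On
$\{\|\xi\|<t_k\}$ we have $F=f_k\circ\tau_k\circ L_k$. Hence
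\[
 \int_{\|\xi\|<t_k}|DF|^2\,dV
 \le M_3\,2^k\,\|L_k\|^2\,|\det L_k|^{-2}
 \le M_3\,2^kb^{2k}a^{-2nk}.
\]
As $b/a=4$, this gives $n_F(t)\le M_4\,2^{(4n+1)k}$ for $t_{k-1}\le t\le t_k$.
The order of $F$ is therefore at most
\[
 \frac{(4n+1)\log2}{\log(\lambda/2)}.
\]
This tends to zero as $R\to\infty$, which proves (b).
\end{proof}

\section{Complements of divisors}\label{sec:log}

To apply Theorem~\ref{thm:general}(ii), we must replace a very free
$\mathbb A^1$-curve by an embedded one that ends at a smooth point of the
boundary. The argument is the logarithmic version of the usual general position
argument for very free curves.

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Write $Y=X\setminus D$, $n=\dim X$, and $E=\gamma^*T_X(-\log D)$. If $\gamma$
misses $D$, then a general small deformation of $\gamma$ is an embedding with
ample normal bundle~\cite[Theorem~II.3.14]{Kol}, and
Theorem~\ref{thm:general}(i) applies in $Y$. Assume now that
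$\gamma(\infty)\in D$.

\smallskip\noindent\emph{Step 1: a single boundary component.}
Suppose two components of $D$ pass through $\gamma(\infty)$, with contact
orders $m_1\ge m_2\ge1$. Blow up their intersection and replace $D$ by its
reduced preimage. This changes neither $Y$ nor $E$, and it replaces the two
contact orders by $m_2$ and $m_1-m_2$. The sum of all contact orders decreases,
so after finitely many steps $\gamma(\infty)$ is a smooth point of $D$. After
precomposing $\gamma$ with $z\mapsto z^2$, we may also assume that every
summand of $E$ has degree at least $2$.

\smallskip\noindent\emph{Step 2: deformations with fixed contact order.}
Choose coordinates $y_1,\ldots,y_n$ near $\gamma(\infty)$ with $D=\{y_1=0\}$.
Let $m$ be the contact order and put $u=1/z$. Attach to $\C_z\times Y$ a chart
with coordinates $(u,t,y_2,\ldots,y_n)$, where $t\ne0$, by the identification
$y_1=u^mt$ for $u\ne0$. The result is a manifold with a submersion onto
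$\PP^1$. The graph of $\gamma$ extends to a section, and its normal bundle is
$E$ because $t\partial_t=y_1\partial_{y_1}$.

Since $H^1(\PP^1,E)=0$, Kodaira's deformation theorem~\cite{K62} shows that the
nearby sections form a complex manifold $\mathcal M$ whose tangent spaces are
the full spaces of sections of their normal bundles. Each point of $\mathcal M$
gives a map $\gamma':\PP^1\to X$ with $\gamma'^*D=m\cdot\infty$. After shrinking
$\mathcal M$, semicontinuity shows that every summand of
$\gamma'^*T_X(-\log D)$ still has degree at least $2$.

\smallskip\noindent\emph{Step 3: general position.}
Sections of these bundles take arbitrary values at two points and have
arbitrary first jets at one point. It follows that the sets
\[
 \{(\gamma',z,z'):z\ne z',\ \gamma'(z)=\gamma'(z')\}\subset\mathcal M\times\C^2,
 \qquad
 \{(\gamma',z):d\gamma'(z)=0\}\subset\mathcal M\times\C
\]
are empty or have codimension $n$. As $n\ge3$, their projections to
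$\mathcal M$ have measure zero. The same holds for the set of $\gamma'$ with
$d(y_2\circ\gamma')(\infty)=0$.

Any $\gamma'$ outside these three sets is an embedding, since $\infty$ is its
only point over $D$. Its image $C$ satisfies the hypothesis of
Theorem~\ref{thm:general}(ii). The normal bundle of $C$ is ample, because it
receives a generically surjective map from the ample bundle $T_X(-\log D)|_C$.
That theorem gives a Fatou--Bieberbach domain in $Y$.

Finally, Chen and Zhu~\cite{CZ} proved that general log Fano complete
intersections with smooth boundary carry very free $\mathbb A^1$-curves. This
includes $\PP^n$ with a general hypersurface of degree at most $n$, and the
last assertion follows.
\end{proof}

\appendix
\section{The union of the balls}\label{app:basin}

The following criterion is the nonautonomous form of the linearization argument
of Rosay and Rudin~\cite[Theorem~9.1]{RR}; compare Wold~\cite{Wo} and the
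abstract basins of Forn\ae ss and Stens\o nes~\cite{FS}. We give the proof
because our maps have no common fixed point, and because
Theorem~\ref{thm:order} uses the uniform estimates.

\begin{lemma}\label{lem:basin}
Let $B=\{\|x\|<r\}\subset\C^n$ and $0<b^2<a\le b<1$. For $k\ge0$, let
$f_k:B\to X$ be injective holomorphic maps into an $n$-dimensional manifold,
with $f_k=f_{k+1}\circ\varphi_k$ for holomorphic maps
$\varphi_k:B\to\frac12B$. Assume that, for all $k$ and all $x\in B$,
\[
 a\|v\|\le\|D\varphi_k(x)v\|\le b\|v\|,\qquad \|D^2\varphi_k(x)\|\le M.
\]
Then there is a biholomorphism $F:\C^n\to U=\bigcup_kf_k(B)$. Moreover, there
are $s>0$, linear maps $L_k$, and injective holomorphic maps
$\tau_k:\{\|\xi\|<s\}\to B$ such that
\[
 a^k\|v\|\le\|L_kv\|\le b^k\|v\|,\qquad
 F=f_k\circ\tau_k\circ L_k\quad\text{on }\{\|\xi\|<sb^{-k}\},
\]
and $D\tau_k$ and $(D\tau_k)^{-1}$ are bounded independently of $k$.
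\end{lemma}
\begin{proof}
Put $p_0=0$ and $p_{k+1}=\varphi_k(p_k)$. For $j\le k$, write
\[
 \varphi_{j,k}=\varphi_{k-1}\circ\cdots\circ\varphi_j,\qquad
 L_{j,k}=D\varphi_{j,k}(p_j),\qquad
 \chi_{j,k}=L_{j,k}^{-1}(\varphi_{j,k}-p_k).
\]
We have $\|\varphi_{j,k}(x)-p_k\|\le b^{k-j}\|x-p_j\|$. Taylor's formula for
$\varphi_k$ at $p_k$ therefore gives
\[
 \|\chi_{j,k+1}(x)-\chi_{j,k}(x)\|
 \le\frac Ma\left(\frac{b^2}{a}\right)^{k-j}\|x-p_j\|^2.
\]
Thus $\chi_{j,k}$ converges uniformly on $B$, as $k\to\infty$, to a holomorphic
map $\chi_j$ satisfying
\begin{equation}\label{eq:koenigs}
 \|\chi_j(x)-(x-p_j)\|\le\frac{M}{a-b^2}\,\|x-p_j\|^2.
\end{equation}
The maps $\varphi_k$, and hence the $\chi_{j,k}$, are injective. Since
$D\chi_j(p_j)=I_n$, Hurwitz's theorem shows that $\chi_j$ is injective.

Set $L_k=L_{0,k}$. The identity
$\chi_j=L_{j,k}^{-1}\circ\chi_k\circ\varphi_{j,k}$ shows that the maps
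$L_k^{-1}\circ\chi_k\circ f_k^{-1}$ agree on the increasing open sets $f_k(B)$.
They define an injective holomorphic map $\chi:U\to\C^n$.

All the points $p_k$ lie in $\frac12B$. By \eqref{eq:koenigs}, Cauchy's
estimates, and the inverse function theorem, $\chi_k$ has an inverse $\tau_k$
on a ball $\{\|\xi\|<s\}$. The radius $s$ and the bounds for $D\tau_k$ and
$(D\tau_k)^{-1}$ are independent of $k$. Hence $\chi(U)$ contains
$\{\|\xi\|<sb^{-k}\}$ for every $k$. So $\chi$ is surjective, and
$F=\chi^{-1}$ has the stated properties.
\end{proof}

\end{document}
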